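# Fixed points and the next-to-top term of knot Floer homology, without fiberedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ni proved that the next-to-top term of the knot Floer homology of a fibered knot bounds the number of fixed points of its monodromy. We extend this bound to all null-homologous knots of positive genus. The next-to-top rank is at least $1+I$ times the top rank, where $I$ counts the fixed point classes that avoid the non-product part of the Seifert surface complement. One extreme case is Ni's theorem. The other is Sivek's conjecture that the next-to-top rank is at least the top rank, which we thereby prove in every closed oriented 3-manifold.

## 1. Introduction

Let $K$ be a knot in a closed, connected, oriented 3-manifold $Y$, with a Seifert surface $F$ of genus $g\ge1$. Put $\mathbb F=\mathbb Z/2$ and
$$r_i=\dim\widehat{HFK}(Y,K,[F],i;\mathbb F).$$

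### Previous results

If $K$ is fibered with fiber $F$, then $r_g=1$. Generalizing [BHS, N1], Ni [N2] proved that the monodromy is freely isotopic to a diffeomorphism with at most $r_{g-1}-1$ fixed points. Ghiggini and Spano [GS] identified the next-to-top term with a fixed point Floer homology of the monodromy. Under further hypotheses they deduced the exact minimum number of fixed points of a nondegenerate area-preserving representative. Alfieri and Tsang [AT] obtained related counts of periodic points for fully punctured pseudo-Anosov maps. All these fixed point statements require a fibration.

For general knots, even the analogue of the consequence $r_{g-1}-1\ge0$ was open. Baldwin and Vela-Vick [BVV] asked whether $r_{g-1}\neq0$ when $g$ is the genus of $K$, and Sivek conjectured that $r_{g-1}\ge r_g$. The conjecture was known for:

- fibered knots [BVV];
- knots in generalized L-spaces with $b_1\le1$ whose top term lies in one $\mathbb Z/2$-grading, with rational coefficients [N3];
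- knots with "$w$-avoiding exterior" [BW];
- knots in $S^3$ of oriented or unoriented torsion order one [Zh], and some other families listed there.

### The new result

Let $F$ be a compact oriented surface of genus $g\ge1$ with one boundary component. Let $\varphi$ be a diffeomorphism of $F$ fixing $\partial F$ pointwise. Let $G\subset F$ be a compact subsurface whose frontier consists of properly embedded arcs. We allow $G=\varnothing$ and $G=F$.

Form the open book with mapping torus $F\times[0,2]/(x,2)\sim(\varphi(x),0)$. Perform any Dehn surgery on any link $L\subset\operatorname{int}G\times(0,1)$. The binding becomes a knot $K\subset Y$ with Seifert surface $F$. Every triple $(Y,K,F)$ arises this way with $G=F$, by the relative Lickorish–Wallace theorem.

A *fixed point class* $\eta$ of $\varphi$ is a class of lifts $\tilde\varphi$ to the universal cover $\tilde F$, up to conjugation by deck transformations. It has an index $\operatorname{ind}\eta\in\mathbb Z$. The Nielsen number $N(\varphi)$ counts the classes of nonzero index [J1].

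Call $\eta$ **$G$-free** if $\tilde\varphi(\tilde G)\cap\tilde G=\varnothing$ for every component $\tilde G$ of the preimage of $G$. Set
$$I(\varphi,G)=\sum_{\eta\ G\text{-free}}|\operatorname{ind}\eta|.$$

**Theorem 1.** *For every such knot,*
$$r_{g-1}\ \ge\ \bigl(1+I(\varphi,G)\bigr)\,r_g .$$

If $G=\varnothing$, every class is $G$-free, so $r_{g-1}-1\ge N(\varphi)$. By Jiang–Guo [JG], $\varphi$ is freely isotopic to a diffeomorphism with $N(\varphi)$ fixed points. Thus Theorem 1 contains Ni's theorem. The case $G=F$ gives the first assertion below.

**Corollary 2 (Sivek's conjecture).** *Every $(Y,K,F)$ with $g\ge1$ satisfies $r_{g-1}\ge r_g$. If $K\subset S^3$ is nontrivial of genus $g$, then for every Maslov grading $d$,*
$$\dim\widehat{HFK}_{d-1}(K,g-1)\ge\dim\widehat{HFK}_d(K,g).$$
*In particular, $\widehat{HFK}(K,g-1)\ne0$.*

Intermediate choices of $G$ give fixed point bounds for non-fibered knots.

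**Corollary 3.** *Suppose $F$ is the Murasugi sum, along a polygon $P$, of a fiber surface $F_0$ with monodromy $\varphi_0$ and an arbitrary connected Seifert surface $F_1$. Then*
$$r_{g-1}\ge\bigl(1+N(\varphi_0)-|\pi_0(P\cap\varphi_0(P))|\bigr)\,r_g .$$

Some restriction on the classes counted is necessary. A monodromy supported in $G$ can be undone by surgery, however many fixed points it has.

The proof works directly with Heegaard diagrams and uses neither symplectic Floer homology nor gauge theory. The diagrams combine Juhász's surface diagrams [Ju2] with the dual arc systems of Lipshitz–Ozsváth–Thurston [LOT]. Studying the differentials between the top two gradings through a single arc is an idea of [BVV], and both differentials are used in [N4, Appendix A]. The neck stretching in Section 5 is modeled on bordered Floer theory.

Section 4 produces the term $r_g$ in Theorem 1, and Section 5 produces the term $I\cdot r_g$. We assume throughout that $r_g>0$.

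## 2. Standard facts

We use Heegaard diagrams for $K$ with basepoints $z_1,w_1,\dots,z_m,w_m$, where $m\ge2$ [OS2]. A diagram is *admissible* if no nonzero nonnegative periodic domain misses all the basepoints. Periodic domains have equal total $z$- and $w$-multiplicity, so this is also admissibility for the $z$'s or the $w$'s alone.

We use twisted coefficients [OS1, §8] in the field $\mathbb K=\mathbb F(t)$. For a closed curve $\gamma$ on the Heegaard surface $\Sigma$, a domain $D$ has weight $t^{\partial_\alpha D\cdot\gamma}$. The differential $\partial$ counts index-one curves covering no basepoint. The maps $Z_v$ and $W_v$ count index-one curves covering $z_v$, respectively $w_v$, once and no other basepoint.

**(F1)** At $t=1$, the homology of $\partial$ is $\widehat{HFK}(Y,K)\otimes V^{\otimes(m-1)}$. Here $V$ has two generators, in (Maslov, Alexander) gradings $(0,0)$ and $(-1,-1)$. Also $r_i=r_{-i}$.

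**(F2)** Consider the complex in which all $w$'s are blocked, and the one in which all $z$'s are blocked. Their filtered homotopy types depend only on the pointed knot, $[F]$, and $[\gamma]\in H_1(Y)$. Hence so do the homology of $\partial$ and the ranks on it of
$$\bar Z=\sum Z_v,\qquad \bar W=\sum W_v,$$
in each Alexander grading.

**(F3)** The maps $Z_v,W_u$ are chain maps. The map $W_uZ_v+Z_vW_u$ is homotopic to the identity if $w_u$ and $z_v$ are adjacent on $K$, and to zero otherwise. This is the count of boundary degenerations [OS2, §5], [Ze, Lemma 2.1]. These have weight $1$, so twisting does not affect the relation.

**(F4)** We count curves in Lipshitz's cylindrical setting [L]. For a split complex structure, a curve is a pair of holomorphic maps
$$u:S\to\Sigma,\qquad\rho:S\to[0,1]\times\mathbb R,$$
with $\rho$ a branched cover. Exactly one boundary arc of $S$ maps to each $\alpha$- and $\beta$-curve. The harmonic function $s=\operatorname{Re}\rho$ equals $1$ on the $\alpha$-boundary and $0$ on the $\beta$-boundary. Generic almost complex structures exist arbitrarily close to a split one. If a domain is a sum of two domains with disjoint supports, then its curves are disjoint unions and the indices add.

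## 3. Heegaard diagrams

### Arcs

Choose thin collars in $G$ of its frontier arcs, missing the projection of $L$. Choose disjoint proper arcs cutting $F$ into discs, including the core arc of each collar. Replace each arc by a *packet* of four close parallel copies. Call the resulting arcs $b_1,\dots,b_n$ and the discs $\Delta_1,\dots,\Delta_m$. Then $n=m+2g-1$.

Choose an interval $A_v$ in the interior of $\partial\Delta_v\cap\partial F$ for each $v$. In the three thin rectangles of a packet, place these intervals alternately at one end and at the other. Let $A=\bigcup A_v$, and let $B$ be the closure of $\partial F\setminus A$.

Let $a_1,\dots,a_n$ be disjoint dual arcs. Thus $a_k$ joins the intervals of the two discs adjacent to $b_k$, crosses $b_k$ at one point $c_k$, and misses the other $b$'s. Choose them with each $\varphi(a_k)$ transverse to the $b$'s. Fix a direction on $\partial F$, to be specified in Lemma 4. Let $z_v$ and $w_v$ be the initial and final points of $A_v$.

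The dual arcs leave $A_v$ in some order $k_1,\dots,k_d$. They cut $\Delta_v$ into a triangle at $z_v$, then $d-1$ hexagons, then a triangle at $w_v$. Regard these regions as the arrows
$$z_v\to k_1\to\dots\to k_d\to w_v$$
of a directed graph $Q$. Each region has an *$A$-side* in $A$ and a *$B$-side* in $B$. For a triangle these are the two halves of its edge on $\partial F$. The four regions at $c_k$ are the two arrows into $k$ and the two arrows out of $k$.

By the alternating choice, one middle arc of each packet is a *source*: both its incoming arrows start at $z$'s. The other is a *sink*: both its outgoing arrows end at $w$'s. No directed cycle passes through these vertices. The arrows between the remaining arcs form disjoint chains, one for each original disc. Hence **$Q$ has no directed cycle**.

### Diagrams

Two pages $F_\alpha,F_\beta$ missing $L$ cut $Y$ into sutured manifolds $M_0,M_1$ with suture $K$. Choose admissible sutured diagrams for them [Ju1, §3], with surfaces $\Sigma_0,\Sigma_1$ bounded by $K$. Call their curves *small*.

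Flow $a_k\subset F_\alpha$ and $b_k\subset F_\beta$ to both $\Sigma_0$ and $\Sigma_1$. This gives closed curves $\alpha_k,\beta_k$ in $\Sigma=\Sigma_0\cup_K\Sigma_1$. The $a_k$ cut $F$ into discs each containing one component of $B$. The $b_k$ cut it into discs each containing one component of $A$. So these curves, the small curves and the points $z_v,w_v$ form a diagram for $(Y,K)$.

We use two such diagrams, both with $F_\alpha=F\times\{1\}$.

- In $\mathcal H$, take $F_\beta=F\times\{1-\delta\}$ and $M_0=F\times[1-\delta,1]$, disjoint from $L$. Then $\Sigma_0=F$ carries only the arcs $a_k,b_k$.
- In $\mathcal H'$, take $F_\beta=F\times\{0\}$ and $M_1=F\times[1,2]$. Then $\Sigma_1=F$ carries only the arcs $\varphi(a_k),b_k$. Let $G^\circ$ be $G$ minus the collars. We take $\Sigma_0$ to agree with $F$, with no small curves, outside $G^\circ$.

For a generator $\mathbf x$, let $e^\alpha_k(\mathbf x)$ be $1$ if its point on $\alpha_k$ lies in $\Sigma_1$, and $0$ otherwise. Define $e^\beta_k$ likewise. The *level* of $\mathbf x$ is
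$$\ell(\mathbf x)=\sum_k e_k^\alpha(\mathbf x)=\sum_k e_k^\beta(\mathbf x)\in\{0,\dots,n\}.$$

For a domain $D$ from $\mathbf x$ to $\mathbf y$ and an arrow $R$, let $f^\alpha(R)$ and $f^\beta(R)$ be the multiplicities of $D$ along the $A$-side and the $B$-side of $R$. Call $D$ *short* if it is nonnegative, both its ends have level at most $1$, and its total basepoint multiplicity is at most $1$.

**Lemma 4.** *For one choice of direction on $\partial F$, both diagrams have the following properties.*

1. *For $*\in\{\alpha,\beta\}$ and each $k$,*
$$\sum_{R\text{ out of }k}f^*(R)-\sum_{R\text{ into }k}f^*(R)=e^*_k(\mathbf x)-e^*_k(\mathbf y).\tag{1}$$
2. *The diagram is admissible.*
3. *The Alexander grading is $g-\ell$.*
4. *If $D$ is short, each $f^*$ is the indicator function of a directed path, possibly empty. The path starts at the vertex with $e^*_k(\mathbf x)=1$, or at the covered $z_v$. It ends at the vertex with $e_k^*(\mathbf y)=1$, or at the covered $w_v$. If both ends have level $0$, then $f^*=0$.*

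*Proof.* (1) The chain $\partial_\alpha D$ runs from $\mathbf x$ to $\mathbf y$. Its net flux out of $\Sigma_1$ along $\alpha_k$ is therefore $e^\alpha_k(\mathbf x)-e^\alpha_k(\mathbf y)$. At each point of $\alpha_k\cap K$, the flux is the jump in the multiplicity of $D$ along $K$, with a sign that depends only on the direction. Choose the direction making this sign positive. This proves (1) for $\alpha$.

For $\beta$ two signs change. The chain $\partial_\beta D$ runs from $\mathbf y$ to $\mathbf x$, and at an endpoint of $b_k$ the curve $K$ passes from an outgoing region to an incoming one.

(2) A nonnegative flow on $Q$ without sources is zero. So a nonnegative periodic domain missing the basepoints vanishes along $K$. Its boundary then consists of small curves, so it is zero.

(3) Push $A$ into the $\beta$-handlebody and $B$ into the $\alpha$-handlebody. Then $F_\alpha$ extends to a Seifert surface meeting $\Sigma$ exactly in $A$. The Alexander gradings of $\mathbf x$ and $\mathbf y$ differ by the intersection number of this surface with a cycle made of $\alpha$-arcs from $\mathbf x$ to $\mathbf y$ and $\beta$-arcs back.

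The $\beta$-arcs miss $A$, and the $\alpha$-arcs meet $K$ only in $A$. So this number is $\ell(\mathbf y)-\ell(\mathbf x)$. Its sign agrees with the sum of (1) over $k$, which reads $\ell(\mathbf y)-\ell(\mathbf x)=n_z(D)-n_w(D)$.

Thus the Alexander grading is a constant minus $\ell$. By (F1), the homology is nonzero in gradings $g$ and $-g-m+1=g-n$. Since $0\le\ell\le n$, the constant is $g$.

(4) Here $f^*$ is a nonnegative integer flow with total supply at most $1$, on a graph without directed cycles. ∎

Fix a packet of nonseparating arcs. Let $\gamma\subset F$ be a closed curve passing once straight across it. In $\mathcal H$ we twist by $\gamma\subset\Sigma_0$. In $\mathcal H'$ we twist by a curve homologous to it in $Y$.

Let $C_i$ be the level-$i$ complex over $\mathbb K$, and $H_i$ its homology. In $\mathcal H$, the domains counted in $C_0$ miss $\Sigma_0$, so $C_0$ is untwisted. Setting $t=1$ can only increase the dimension of homology. Hence (F1) gives
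$$\dim H_0=r_g,\qquad\dim H_1\le r_{g-1}+(m-1)r_g.\tag{2}$$
From now on we consider the maps $Z_v:H_0\to H_1$ and $W_v:H_1\to H_0$.

## 4. The contribution of the top term

**Proposition 5.** $\dim\ker\bar Z\le\operatorname{rank}\bar W$.

*Proof.* By (F2) we may work in $\mathcal H$. Let $k$ and $k'$ be the source and the sink in the packet crossed by $\gamma$.

*Step 1: two isomorphic subdiagrams.* The arcs $a_k,b_k,a_{k'},b_{k'}$ run along a band $N\subset\Sigma_0$. Up to reflection, their left-to-right orders at its two ends are
$$\alpha_k,\beta_k,\beta_{k'},\alpha_{k'}\qquad\text{and}\qquad\beta_k,\alpha_k,\alpha_{k'},\beta_{k'}.$$

The two $a$-arcs are parallel, and so are the two $b$-arcs. In $\Sigma_1$, outside a collar of $K$, we may therefore take $\alpha_k,\alpha_{k'}$ to be very close parallel arcs, and likewise $\beta_k,\beta_{k'}$. Arrange that they enter the collar at both ends in the order $\alpha_k,\alpha_{k'},\beta_k,\beta_{k'}$, and that they cross minimally in the collar. Lengthen $N$ to include these two pieces of the collar.

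For $j\in\{k,k'\}$, the curves $\alpha_j$ and $\beta_j$ now meet in exactly two points of $N$. These points bound a bigon, and one of them is $c_j$.

Let $\mathcal E_j$ be the sutured diagram on $\Sigma_1\cup N$ consisting of the small curves together with $\alpha_j,\beta_j$. Its domains must vanish at the boundary, and we forget the basepoints. The diagrams $\mathcal E_k$ and $\mathcal E_{k'}$ are related by a diffeomorphism that is isotopic to the identity and fixes the intersection points of the small curves.

Let $E_j$ be the twisted complex of $\mathcal E_j$. The weight of a domain $D$ is read from the coefficient of $\partial_\alpha D$ at the single point $\gamma\cap\alpha_j$. Moving this point along $\alpha_j$ only rescales generators by powers of $t$. So we may take the weight to be $\tau^e$, where $e$ is the multiplicity of $D$ on the bigon and $\tau=t^{\pm1}$ is the same for both values of $j$.

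*Step 2: a composite that vanishes.* Name the two points so that the bigon runs from $q$ to $p$. At each of them, two opposite quadrants lie in regions touching the boundary. Let $e_p,e_q$ be the multiplicities in the quadrants opposite the bigon. A domain from $\mathbf x$ to $\mathbf y$ satisfies
$$e+e_p=[p\in\mathbf y]-[p\in\mathbf x],\qquad e+e_q=[q\in\mathbf x]-[q\in\mathbf y],\tag{3}$$
where a bracket is $1$ if the statement holds and $0$ otherwise.

It follows that $\mathcal E_j$ is admissible. It also follows that the generators containing $p$ span a subcomplex, and those containing $q$ span a quotient complex. Both are the complex of the small curves, which is $C_0$. Write
$$\iota_j:C_0\to E_j,\qquad\pi_j:E_j\to C_0$$
for the inclusion and the projection.

By (3), a nonnegative domain has $e\le1$. If $e=1$, then $e_p=e_q=0$, so the domain is the disjoint union of the bigon and another domain. For an index-one holomorphic curve the other domain is zero. Therefore
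$$\partial_{E_j}=\partial'+\tau\,\iota_j\pi_j,$$
where the matrices of $\partial'$ and $\iota_j\pi_j$ have entries in $\mathbb F$.

Let $\xi$ be a cycle. Differentiating $\partial_{E_j}\xi=0$ with respect to $\tau$ gives $\iota_j\pi_j\xi=\partial_{E_j}(d\xi/d\tau)$. Hence, on homology,
$$\operatorname{im}\pi_{j*}\subset\ker\iota_{j*}.\tag{4}$$

The complexes $E_k$ and $E_{k'}$ differ only by a change of almost complex structure. Continuation maps and their homotopies count nonnegative domains, so by (3) they preserve the subcomplex $C_0$. Thus there is a grading-preserving automorphism $\theta$ of $H_0$ with
$$\theta(\ker\iota_{k*})=\ker\iota_{k'*}.\tag{5}$$

*Step 3: comparison with the knot complex.* By adding the points $c_l$ for all $l\ne j$, identify the generators of $E_j$ with the level-zero generators of $\mathcal H$ together with the level-one generators omitting $c_j$.

A nonempty directed path ending at the source $k$ is one of its two $z$-triangles. By Lemma 4(4), $E_k$ is therefore a quotient complex of $(C_0\oplus C_1,\partial+\bar Z)$. Indeed, the domains counted in this quotient meet $\Sigma_0$ only in those triangles, and their curves are curves of $\mathcal E_k$ together with trivial strips.

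Comparing (1) with (3) shows that $c_k=q$. So the projection of $(C_0\oplus C_1,\partial+\bar Z)$ to $C_0$ factors through $\pi_k$. Its image on homology is $\ker\bar Z$, whence
$$\ker\bar Z\subset\operatorname{im}\pi_{k*}.$$

Similarly, a nonempty path starting at the sink $k'$ is one of its two $w$-triangles. So $E_{k'}$ is a subcomplex of $(C_0\oplus C_1,\partial+\bar W)$, and $c_{k'}=p$. The inclusion of $C_0$ into this complex factors through $\iota_{k'}$. Its kernel on homology is $\operatorname{im}\bar W$, whence
$$\ker\iota_{k'*}\subset\operatorname{im}\bar W.$$

Together with (4) and (5), these inclusions give
$$\theta(\ker\bar Z)\subset\operatorname{im}\bar W.\tag{6}$$
This proves the proposition. ∎

**Lemma 6.** *Suppose $H_1=H'\oplus H''$, with $Z_v(H_0)\subset H''$ and $W_v(H')=0$ for all $v$. Then $\dim H''\ge m\,r_g$.*

*Proof.* Assemble the maps into $Z:H_0^m\to H''$ and $W:H''\to H_0^m$. There is no level $-1$. So by (F3), $WZ$ is the incidence matrix of an $m$-cycle, tensored with the identity of $H_0$. Its kernel is the diagonal, and its image consists of the tuples with sum zero. Consequently
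$$\operatorname{rank}WZ=(m-1)r_g,$$
$$\operatorname{rank}Z=mr_g-\dim\ker\bar Z,\qquad\operatorname{rank}W=(m-1)r_g+\operatorname{rank}\bar W.$$
By Sylvester's inequality and Proposition 5,
$$\dim H''\ge\operatorname{rank}Z+\operatorname{rank}W-\operatorname{rank}WZ\ge mr_g.\qquad∎$$

**Proof of Corollary 2.** Lemma 6 with $H'=0$, together with (2), gives $r_{g-1}\ge r_g$.

In $S^3$ the twisting is trivial. The maps $Z_v$ and $W_v$ have Maslov degrees $-1$ and $+1$, and (6) holds in each degree. Applying the proof of Lemma 6 degree by degree gives $\dim(H_1)_{d-1}\ge m\dim(H_0)_d$. By (F1),
$$\dim(H_1)_{d-1}=\dim\widehat{HFK}_{d-1}(K,g-1)+(m-1)\dim\widehat{HFK}_d(K,g).$$
The graded inequality follows. Nonvanishing follows from genus detection [OS3]. ∎

## 5. The contribution of fixed points

We now work in $\mathcal H'$. A level-one generator $\mathbf x$ has exactly one point $x$ in $\Sigma_1=F$.

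### A homotopy produced by neck stretching

Let $D$ be a short domain from $\mathbf x$ to $\mathbf y$, with at least one end of level one. Let $x,y$ be the points of $\mathbf x,\mathbf y$ in $\Sigma_1$. For an end of level zero, use the covered basepoint instead.

Let $\Gamma_\alpha$ be the union of all the arcs $\varphi(a_k)$ and the $A$-sides of the arrows with $f^\alpha=1$. Let $\Gamma_\beta$ be the union of all the $b_k$ and the $B$-sides of the arrows with $f^\beta=1$. Both are forests, by Lemma 4(4).

Insert a flat neck $[0,\lambda]\times K$ between $\Sigma_1$, attached at $0$, and $\Sigma_0$. Extend the curves across it by straight lines.

**Lemma 7.** *For large $\lambda$ the following holds. If $D$ has a holomorphic representative for the split structure, then there are paths from $x$ to $y$ in $\Gamma_\alpha$ and in $\Gamma_\beta$ that are homotopic in $F$ rel endpoints.*

*Proof.* Let $(u,\rho)$ be the representative. Let $N_\alpha,N_\beta$ be fixed thin neighborhoods of the $\alpha$- and $\beta$-arcs in $\Sigma_1$ and the neck. In Steps 1 and 2 we ignore the components of $S$ on which $u$ is constant.

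*Step 1.* We claim that there is $\varepsilon\in(0,\frac14)$, independent of $\lambda$ and of the curve, such that over $\Sigma_1\cup([0,\lambda-1]\times K)$,
$$\begin{aligned}s\ge1-\varepsilon&\ \Longrightarrow\ u\in N_\alpha\cup([0,\lambda]\times A),\\ s\le\varepsilon&\ \Longrightarrow\ u\in N_\beta\cup([0,\lambda]\times B).\end{aligned}\tag{7}$$

On the complement of the $\alpha$-curves, let $h$ be the maximum of $s$ on the fibers of $u$, with $h=0$ on empty fibers. It is upper semicontinuous, by properness. A positive maximum is attained at an interior point of $S$. The average of $s$ over the local sheets at that point is a harmonic minorant of $h$ with the same value there. So $h$ is subharmonic, and $0\le h\le1$.

Every point of $(\Sigma_1\setminus N_\alpha)\cup([0,\lambda-1]\times B)$ lies in a fixed compact part of one of finitely many connected model surfaces, which do not depend on $\lambda$:

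- a component of $(\Sigma_1\cup([0,2)\times K))\setminus\boldsymbol\alpha$; or
- a translate of $(-1,1)\times J$, where $J$ is a component of $K\setminus\boldsymbol\alpha$ meeting $B$.

Each model contains a copy of a component of $B$, including its two basepoints. At least one of these is not covered by $D$, so $h$ vanishes on a fixed neighborhood of it. The two-constants theorem gives $h\le1-2\varepsilon$ on the compact parts, for a uniform $\varepsilon>0$. This proves the first implication. The second is symmetric.

*Step 2.* The image of $\partial S$ in each $\alpha_k$ or $\beta_k$ is connected, so these images have at most $4n$ endpoints in total. Choose a subneck of length $\lambda/(4n+1)$ with no such endpoint in its interior. There $u(\partial S)$ is a union of full lines.

The multiplicities of $D$ in the neck are at most $1$. So over each strip between consecutive lines, $u$ has degree $0$ or is a biholomorphism. No interior point of $S$ maps to one of these lines: together with the boundary point over the same place, it would force multiplicity at least $2$. Thus the preimage of the subneck is a disjoint union of flat strips with their long edges on $\partial S$.

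On each strip, $s$ is a bounded harmonic function with value $0$ or $1$ on each long edge. As $\lambda\to\infty$, its restriction to the middle cross-section converges in $C^1$ to the affine interpolation of these values, uniformly in the curve.

Let $K'$ be the middle circle of the subneck. For large $\lambda$, each arc of $u^{-1}(K')$ is of one of three kinds:

- both ends are on $\boldsymbol\alpha$, and $s>1-\varepsilon$ on the arc;
- both ends are on $\boldsymbol\beta$, and $s<\varepsilon$ on the arc;
- it has one end on each, and $s$ has nonzero derivative along it.

The $\alpha$- and $\beta$-endpoints on $K$ are separated by basepoints. So there is exactly one arc of the third kind if $D$ covers a basepoint, and none otherwise.

*Step 3.* Let $\Sigma^+$ be the side of $K'$ containing $\Sigma_1$. Put $S^+=u^{-1}(\Sigma^+)$ and $\Omega=[\varepsilon,1-\varepsilon]\times\mathbb R$.

Suppose first that no basepoint is covered. Then $\rho^{-1}(\Omega)$ misses $u^{-1}(K')$. So $\rho:S^+\cap\rho^{-1}(\Omega)\to\Omega$ is a branched cover. Its degree is the level, which is $1$. We obtain a map
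$$\sigma=u\circ\rho^{-1}:\Omega\to\Sigma^+$$
converging to $x$ and $y$ at the two ends.

If $\sigma$ is constant, then $x=y$ and constant paths suffice. Otherwise, collapse the neck. By (7), and because $u$ has image in the support of $D$, the two edges of $\sigma$ lie in regular neighborhoods of $\Gamma_\alpha$ and $\Gamma_\beta$. After retracting the edges onto these forests, $\sigma$ is the required homotopy.

Now suppose a basepoint is covered, and let $\kappa$ be the arc of the third kind. Then $\rho(\kappa)$ is a graph over the $s$-interval, and it cuts $\Omega$ into two halves. Over each half, the degree of $\rho|_{S^+}$ is the level at the corresponding end. These degrees are $1$ and $0$.

So $\sigma$ is defined on the half of degree one. Since $\rho$ is a local diffeomorphism along $\kappa$, the $S^+$-side of $\kappa$ maps into that half. Hence $\sigma$ extends continuously to $\rho(\kappa)\cap\Omega$, with values in $u(\kappa)$. By (7), this part of the boundary of $\sigma$ runs from $A$ to $B$, through the covered basepoint. Split it at the basepoint and append the two pieces to the two edges. This gives the required homotopic paths. ∎

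### The splitting

Each point $x\in\varphi(a_k)\cap b_k$ determines a fixed point class $\eta(x)$, as follows. Choose a lift $\tilde x$. Let $\tilde b_k$ be the lift through $\tilde x$, and let $\tilde a_k$ be the lift crossing $\tilde b_k$. Then $\eta(x)$ is the class of the unique lift $\tilde\varphi$ with $\tilde x\in\tilde\varphi(\tilde a_k)$. Put $\operatorname{sgn}x=1$ if $\varphi(a_k)$ crosses $b_k$ at $x$ in the same direction as $a_k$ does, and $\operatorname{sgn}x=-1$ otherwise.

Let $\eta_\partial$ be the class of the fixed circle $\partial F$. Collapsing each $A_v$ turns the spine $A\cup\bigcup a_k$ into a graph. Its $m$ vertices are fixed and lie in $\eta_\partial$. The image of the edge $a_k$ is read from the crossings of $\varphi(a_k)$ with the $b$'s. The Reidemeister trace formula [H] therefore says
$$\sum_{x:\ \eta(x)=\eta}\operatorname{sgn}x=m\,[\eta=\eta_\partial]-\operatorname{ind}\eta.\tag{8}$$

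Call the sinks of the packets in the frontier collars *gates*. They cut $F$ into an inner part, which lies in $G$ and contains $G^\circ$, and an outer part. Call each remaining index $k$ *inner* or *outer* according to the position of $b_k$. We record four consequences of the construction.

**(a)** No directed path contains both an inner and an outer vertex. Such a path would have to pass through a gate, and gates are sinks.

**(b)** If $k$ is not inner, the regions at $c_k$ miss $G^\circ$. So $f^\alpha=f^\beta$ on every arrow at $k$.

**(c)** If $j$ is not inner, the only intersection point on $\alpha_j$ or $\beta_j$ in $\Sigma_0$ is $c_j$. Suppose a level-one generator $\mathbf x$ has $x\in\varphi(a_k)\cap b_l$, with $k$ or $l$ not inner. Then $k=l$, and $\mathbf x$ is obtained from a level-zero generator by replacing $c_k$ with $x$.

**(d)** If $k$ is not outer, the connected set $a_k\cup b_k$ lies in $G$. So $\eta(x)$ is not $G$-free for any $x\in\varphi(a_k)\cap b_k$.

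Let $\mathcal F$ be the set of $G$-free classes other than $\eta_\partial$. For $\eta\in\mathcal F$, let $C_\eta\subset C_1$ be spanned by the generators with $x\in\varphi(a_k)\cap b_k$ for some $k$ and $\eta(x)=\eta$. By (d), such a $k$ is outer. Let $C''$ be spanned by all other level-one generators.

**Proposition 8.** *For large $\lambda$ and a generic almost complex structure close to the split one,*
$$C_1=C''\oplus\bigoplus_{\eta\in\mathcal F}C_\eta$$
*as complexes. Moreover, $Z_v(C_0)\subset C''$, $W_v(C_\eta)=0$, and $\dim H(C_\eta)\ge r_g\,|\operatorname{ind}\eta|$.*

*Proof.* Let $D$ be a short domain with a representative for the split structure. Suppose one end, say $\mathbf x$, lies in $C_\eta$ and has outer index $k$. We show that the other end $\mathbf y$ also lies in $C_\eta$. The argument is the same whichever end is the initial one.

Follow the paths $f^\alpha$ and $f^\beta$ from their common endpoint $k$. By (a) and (b), they coincide and contain no inner vertex. Choose $\tilde x,\tilde a_k,\tilde b_k,\tilde\varphi$ as in the definition of $\eta(x)$. Lift the common chain of regions, starting at the crossing of $\tilde a_k$ and $\tilde b_k$.

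Suppose $\mathbf y$ has level one. The lifted chain ends at a crossing pair $\tilde a_l,\tilde b_l$. The path in $\Gamma_\beta$ from $x$ to $y$ lifts to a path from $\tilde x$ to $\tilde b_l$. Since $\varphi$ fixes $\partial F$, the path in $\Gamma_\alpha$ lifts to a path from $\tilde x$ to $\tilde\varphi(\tilde a_l)$. By Lemma 7 these lifts have the same endpoint. Hence $\eta(y)=\eta$.

Suppose instead that $\mathbf y$ has level zero. The lifted chain ends at a lift $\tilde y$ of a basepoint, and the two lifted paths end at $\tilde y$ and $\tilde\varphi(\tilde y)$. By Lemma 7 these points are equal. Then $\eta=\eta_\partial$, which is excluded.

Now fix $\lambda$. By admissibility there are only finitely many short domains. Boundary degenerations and nonconstant closed components cover at least two basepoints, so they cannot occur in a limit of curves with short domain. By Gromov compactness, for almost complex structures close enough to the split one, every short domain with a representative is a concatenation of short domains with split representatives. Applying the above to each piece proves the splitting and the assertions about $Z_v$ and $W_v$.

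It remains to estimate $H(C_\eta)$. By (c), $C_\eta=X_\eta\otimes C_0$ as a vector space, where $X_\eta$ is spanned by the points $x$ with $\eta(x)=\eta$.

The path of a domain counted in $C_\eta$ has only outer vertices. So the domain vanishes near the whole boundary of the inner part of $\Sigma_0$. It is therefore a sum of two domains with disjoint supports, one inside that part and one outside. For an index-one curve, exactly one of the two is nonzero. The inside domains are exactly those counted in $C_0$. The counts for outside domains do not depend on the $C_0$-factor.

Hence $C_\eta=X_\eta\otimes C_0$ as complexes, for some differential on $X_\eta$. Replacing $c_k$ by $x$ multiplies the intersection sign of a generator by $\operatorname{sgn}x$, up to an overall sign. So the differential on $X_\eta$ reverses $\operatorname{sgn}$. By (8), $\dim H(X_\eta)\ge|\operatorname{ind}\eta|$. The Künneth formula finishes the proof. ∎

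## 6. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** By Proposition 8 and Lemma 6, $\dim H(C'')\ge mr_g$. Combining this with (2),
$$r_{g-1}+(m-1)r_g\ \ge\ \dim H(C'')+\sum_{\eta\in\mathcal F}\dim H(C_\eta)\ \ge\ mr_g+r_g\sum_{\eta\in\mathcal F}|\operatorname{ind}\eta|.$$
If $G\ne\varnothing$, then $G$ meets $\partial F$. So $\eta_\partial$ is not $G$-free, and the theorem follows.

If $G=\varnothing$, then $r_g=1$ and we must also account for $i=\operatorname{ind}\eta_\partial$. In this case $C''$ is spanned by the points of class $\eta_\partial$. By (8), its Euler characteristic is $\pm(m-i)$. Every fixed point class on a surface of negative Euler characteristic has index at most $1$ [JG, J2].

If $i\le0$, the Euler characteristic gives $\dim H(C'')\ge m+|i|$. If $i=1$, this dimension is at least $m$ and has the parity of $m-1$, so it is at least $m+1$. In both cases the displayed lower bound improves by $|i|$, as required. ∎

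**Proof of Corollary 3.** The surface $F_1$ is obtained from a page of the open book $(F_1,\mathrm{id})$ by surgery in $F_1\times(0,1)$. The Murasugi sum of the open books $(F_0,\varphi_0)$ and $(F_1,\mathrm{id})$ has monodromy $\varphi=\varphi_0\cup\mathrm{id}$. So Theorem 1 applies with $G=F_1$.

Call a class of $\varphi_0$ *bad* if one of its lifts satisfies $\tilde\varphi_0(\tilde P)\cap\tilde P\ne\varnothing$ for some lift $\tilde P$ of $P$. Since $P$ is simply connected, each path component of $P\cap\varphi_0(P)$ accounts for at most one bad class.

Let $\tilde\varphi_0$ represent a class of nonzero index that is not bad. Extend it from $\tilde F_0\subset\tilde F$ to a lift $\tilde\varphi$ of $\varphi$. Each component of $\tilde F\setminus\tilde F_0$ is attached along one side of one $\tilde P$, so $\tilde\varphi$ moves it off itself. Thus $\tilde\varphi$ and $\tilde\varphi_0$ have the same fixed points, none of which lies over $P$. Their classes therefore have the same index, and distinct such classes remain distinct.

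Every component $\tilde G$ lies either in one component of $\tilde F\setminus\tilde F_0$, or in the union of one $\tilde P$ with the components attached to it. In both cases $\tilde\varphi(\tilde G)\cap\tilde G=\varnothing$. Hence
$$I(\varphi,G)\ge N(\varphi_0)-|\pi_0(P\cap\varphi_0(P))|.\qquad∎$$
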